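\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A Carleson theorem for multipliers of Marcinkiewicz type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the supremum over all modulations of a Marcinkiewicz multiplier on the line is bounded on $L^p$ for $1<p<\infty$. This contains both the Marcinkiewicz multiplier theorem and the Carleson--Hunt theorem. For the class of symbols of bounded $s$-variation on dyadic intervals, we show that the estimate holds precisely when $s<2$ and $p>s$.
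\end{abstract}

\maketitle

\section{Introduction}

Given a bounded symbol $m$ on $\R$, define $T_m$ by $\widehat{T_mf}=m\hat f$, and define its \emph{maximal modulation}, for Schwartz $f$, by
$$\CC_mf(x)=\sup_{N\in\R}|T_{m(\cdot-N)}f(x)|=\sup_{N\in\R}\Big|\int m(\xi-N)\hat f(\xi)e^{2\pi ix\xi}\,d\xi\Big|.$$
By the theorem of M. Riesz, $T_m$ is bounded on $L^p$, $1<p<\infty$, when $m$ is the indicator of a half-line. There are two classical extensions of this fact. The Marcinkiewicz theorem allows a jump in every dyadic block. The Carleson--Hunt theorem \cite{carleson,hunt} allows the position of a single jump to depend on $x$. We consider two questions.
\begin{itemize}
\item Can both extensions be made at once? That is, is $\CC_m$ bounded on $L^p$ for every Marcinkiewicz multiplier?
\item If so, how much variation may $m$ have on each dyadic block?
\end{itemize}

\begin{definition}
Let $1\le s<\infty$. The $s$-variation of $m$ on an interval is the supremum of $(\sum_i|m(\xi_{i+1})-m(\xi_i)|^s)^{1/s}$ over increasing sequences in that interval. We let $\|m\|_{V_s}$ be the sum of $\sup|m|$ and the supremum of the $s$-variations on the blocks $\pm[2^k,2^{k+1}]$, $k\in\Z$. If this is finite, $m$ is a \emph{$V_s$ multiplier}. The \emph{Marcinkiewicz multipliers} are the $V_1$ multipliers.
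\end{definition}

The first question has a positive answer.

\begin{theorem}\label{marc}
If $m$ is a Marcinkiewicz multiplier and $1<p<\infty$, then
$$\|\CC_mf\|_p\le C_p\|m\|_{V_1}\|f\|_p.$$
\end{theorem}

Coifman, Rubio de Francia and Semmes \cite{crs} proved that $T_m$ is bounded on every $L^p$, $1<p<\infty$, for all $V_2$ multipliers. For $\CC_m$ the range is different, and we determine it completely.

\begin{theorem}\label{vs}
If $1\le s<2$ and $s<p<\infty$, then
$$\|\CC_mf\|_p\le C_{p,s}\|m\|_{V_s}\|f\|_p.$$
Conversely, if $1\le p<\infty$ and either $p\le s$ or $s\ge2$, there is a $V_s$ multiplier for which $\CC_m$ is unbounded on $L^p$.
\end{theorem}

Write $S_\omega=T_{1_\omega}$. One consequence is that in the Littlewood--Paley inequality with sharp cutoffs, the origin of the dyadic decomposition may be chosen separately at each point.

\begin{corollary}\label{lp}
Let $\omega$ run over the blocks $\pm[2^k,2^{k+1}]$. For $1<p<\infty$,
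$$\Big\|\sup_{N\in\R}\Big(\sum_\omega|S_{N+\omega}f|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p.$$
\end{corollary}

The Marcinkiewicz theorem remains true for lacunary sets of any finite order \cite{ss}. Theorem \ref{marc} is special to order one.

\begin{theorem}\label{two}
There is a bounded symbol $m$, constant on the complementary intervals of a lacunary set of order two, such that $\CC_m$ is unbounded on every $L^p$, $1\le p<\infty$.
\end{theorem}

Two lines of earlier work are closest to these results. The first treats Calder\'on--Zygmund kernels. It begins with Sj\"olin \cite{sjolin}, and by the general theorem of Zorin-Kranich \cite[Theorem 1.1]{zk},
\begin{equation}\label{mikhlin}
\|\CC_mf\|_p\lesssim\|f\|_p\quad(1<p<\infty)\qquad\text{if }|m^{(i)}(\xi)|\lesssim_i|\xi|^{-i}\text{ for all }i\ge0.
\end{equation}
The kernel of a Marcinkiewicz multiplier, however, need not be locally integrable away from the origin. The second line treats symbols of finite variation on the whole of $\R$. Let $\mathcal V^rf(x)$ be the supremum of $(\sum_i|S_{\omega_i}f(x)|^r)^{1/r}$ over finite families of disjoint bounded intervals. Oberlin, Seeger, Tao, Thiele and Wright \cite[Theorem 1.2]{osttw} proved that
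\begin{equation}\label{var}
\|\mathcal V^rf\|_p\lesssim\|f\|_p\qquad(r>2,\ r'<p<\infty).
\end{equation}
Oberlin \cite{oberlin} deduced a bound for the supremum of $|T_mf|$ over all symbols with $\sup|m|\le1$ and global $s$-variation at most one, when $s<2$ and $p>s$. Under the dyadic hypothesis such a supremum is unbounded, even over the dilates of one smooth symbol \cite{cghs}. Our proof uses \eqref{mikhlin} and \eqref{var}, and Theorem \ref{vs} contains both of them (see Section \ref{negative}). We know of no earlier bound for $\CC_m$ on the Marcinkiewicz class, even on $L^2$.

Our starting point is the work of Tao and Wright \cite{tw}. They showed that $V_s$ multipliers with $s<2$ map $L\log^{1/2}L$ locally to $L^{1,\infty}$, and that the exponent $1/2$, which comes from Zygmund's inequality for lacunary series, is sharp. Extensions to other singular sets and to several parameters, always for a fixed multiplier, are in \cite{bcpv,six,bp}.

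The difficulty in Theorem \ref{marc} can be seen when $m$ has one jump $\xi_k$ in each block. A single frequency $\zeta$ of $f$ then meets a jump for infinitely many modulations $N=\zeta-\xi_k$, so the counting of trees in the usual proofs of Carleson's theorem breaks down. On the other hand, a modulation for which \emph{two} frequencies of $f$ meet jumps is determined by those frequencies, because the $\xi_k$ are lacunary. We show that the counting can be restored, with polynomial losses, after discarding one dyadic block for each pair $(x,N)$. Zygmund's inequality gives enough integrability to absorb these losses, and \eqref{var} controls the discarded block.

The counterexamples are in Section \ref{negative}. Section \ref{lacunary} and the Appendix contain estimates for lacunary sums. In Section \ref{positive} we state the main estimate and deduce the positive results from it; the proofs are completed in Sections \ref{fine-sec}, \ref{select-sec} and \ref{chain-sec}. Section \ref{remarks} gives consequences.

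\section{Notation}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ depends only on exponents such as $p,q,s,\eps$. We put $e(x)=e^{2\pi ix}$ and $H=1_{(0,\infty)}$. The Hardy--Littlewood maximal operator is $M$. The \emph{spectrum} of a function is the support of its Fourier transform.

From Section \ref{lacunary} on, $k$ runs over a finite set $K\subset10\Z$ and $j$ over a finite range of integers $j_0\le j\le j_1$. No constant depends on $K,j_0,j_1$. The letters $I,J,S$ denote dyadic intervals of length $2^{-j}$ for such $j$. We write $|I|=2^{-j(I)}$, let $x_I$ be the centre of $I$, and let $I_j(x)$ be the dyadic interval of length $2^{-j}$ containing $x$. Inclusions need not be strict. The notation $k\succ j$ means $k\ge j+20$, and $k\succ I$ means $k\succ j(I)$. Numbers $\alpha_I\ge0$ are \emph{$L$-Carleson} if $\sum_{I\subset J}\alpha_I|I|\le L|J|$ for all $J$.

Fix a Schwartz function $\chi\ge0$ with spectrum in $[-\frac12,\frac12]$, positive on $[-1,1]$, whose integer translates sum to $1$. Put
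$$\chi_I(x)=\chi\Big(\frac{x-x_I}{|I|}\Big),\quad w_I(x)=\Big(1+\frac{|x-x_I|}{|I|}\Big)^{-1},\quad\|h\|_I=\sup_I|h|+|I|\sup_I|h'|.$$
For a vector $v=(v_k)$ of functions or constants, $\|v\|_I=(\sum_k\|v_k\|_I^2)^{1/2}$.

Fix a smooth $\rho\ge0$ of integral $1$ supported in $[1,2]$, and put $\rho_j=2^{-j}\rho(2^{-j}\cdot)$. Then $\phi=H*(\rho_0-\rho_1)$ is smooth and supported in $[1,4]$, and
\begin{equation}\label{telescope}
H*\rho_j-H*\rho_{j+1}=\phi(2^{-j}\cdot).
\end{equation}
Let $D_j^\theta$ be the multiplier with symbol $\phi(2^{-j}(\cdot-\theta))$. Let $P_k$ be a smooth Littlewood--Paley multiplier whose symbol is $1$ on $[2^{k-1},2^{k+2}]$ and is supported in $[2^{k-2},2^{k+3}]$.

If each $g_k$ has spectrum in $\theta+[2^{k-1},2^{k+2}]$, then
\begin{equation}\label{partial}
\sup_l\Big|\sum_{k<l}g_k\Big|+\sup_l\Big|\sum_{k\ge l}g_k\Big|\lesssim M\Big(\sum_kg_k\Big).
\end{equation}
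Indeed, $\sum_{k<l}g_k$ is the convolution of the full sum with a modulated, $L^1$-normalized bump function.

A \emph{comb} consists of frequencies $\xi_k\in[2^k,2^{k+1}]$ and coefficients $|c_k|\le1$, $k\in K$. Its $k$th \emph{tooth} is the symbol $c_kH(\cdot-\xi_k)$. We write $z_k(x)=e(\xi_kx)$.

\section{Negative results}\label{negative}

All the examples come from one construction, modelled on the one for dilations in \cite{cghs}. Let $g_1,g_2,\dots$ be uniformly bounded, compactly supported symbols, each of which is repeated infinitely often. Choose $k_{l+1}\ge k_l+10$ so that $g_l$ is supported in $|\xi|\le2^{k_l-3}$, and put
$$m=\sum_lg_l(\cdot-N_l),\qquad N_l=3\cdot2^{k_l-1}.$$
The $l$th term is supported inside $[2^{k_l},2^{k_l+1}]$, and $m(\xi+N_l)=g_l(\xi)$ for $|\xi|\le2^{k_l-1}$. Hence, for Schwartz $f$ with compact spectrum,
\begin{equation}\label{universal}
\CC_mf\ge\sup_l|T_{g_l}f|.
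\end{equation}

\subsection{The estimate fails for $V_s$ multipliers when $p\le s<2$}
Let the $g_l$ list the functions $\sum_ib_i1_{\omega_i}$ with disjoint bounded intervals $\omega_i$, rational data, and $\sum|b_i|^s\le1$. These have $s$-variation at most $2$, so $m$ is a $V_s$ multiplier. By duality the right side of \eqref{universal} is $\mathcal V^{s'}f$. For $s>1$ this operator is unbounded on $L^p$ when $p\le s$, by \cite[Section 2]{osttw}. For $s=p=1$ it dominates $S_{[0,1]}$, which is unbounded. The same symbol shows that Theorem \ref{vs} contains \eqref{var}.

\subsection{The estimate fails for $V_s$ multipliers when $s\ge2$}
Take $s=2$ in the previous example. The operator $\mathcal V^2$ is unbounded on every $L^p$; see again \cite[Section 2]{osttw}. Since $V_2\subset V_s$ for $s\ge2$, this completes the negative part of Theorem \ref{vs}. The symbol even belongs to the class $R_2$ of \cite{crs,tw}.

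\subsection{The estimate fails for lacunary sets of order two}
Let the $g_l$ list the functions $\sum_{i=1}^L\pm1_{[2^i,2^{i+1})}$, for all $L$ and all signs. The jumps of $m$ lie at points $N_l+2^i$ with $i\le k_l-3$, and these form a lacunary set of order two. Put $f(x)=\chi(x)\sum_{i=1}^Le(3\cdot2^{i-1}x)$. Then $\|f\|_p\lesssim L^{1/2}$ by the $L^p$ estimate for lacunary series. Choosing the signs at each $x$ in \eqref{universal} gives $\CC_mf\ge L\chi/2$. Letting $L\to\infty$ proves Theorem \ref{two}.

\section{Lacunary sums}\label{lacunary}

In this section a comb and an exponent $4\le q<\infty$ are fixed. We begin with a form of the Carleson embedding theorem, in which intervals may be repeated.

\begin{lemma}\label{embed}
Let $2\le p<\infty$. If $(\alpha_I)$ is $L$-Carleson and $\|h_I/w_I\|_{2p}\lesssim|I|^{1/2p}$, then
$$\Big\|\sum_I\alpha_Ih_I\Big\|_p^p\lesssim L^{p-1}\sum_I\alpha_I|I|.$$
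\end{lemma}

\begin{proof}
Let $\|g\|_{p'}=1$ and $g^*=(M|g|^r)^{1/r}$, where $r=(2p)'<p'$. H\"older's inequality gives $\int|h_Ig|\lesssim|I|\inf_Ig^*$. Applying the Carleson condition to the level sets of $g^*$ gives $\sum\alpha_I|I|(\inf_Ig^*)^{p'}\le L\|g^*\|_{p'}^{p'}\lesssim L$. Now use H\"older's inequality in $I$.
\end{proof}

\begin{lemma}\label{treesum}
Let $\psi_{I,k}$, $k\succ I$, be finitely many functions with spectra in $\theta+\xi_k+|I|^{-1}[\frac12,5]$ and with $|\psi_{I,k}|\lesssim\gamma_{I,k}w_I^2$. Suppose that the numbers $\gamma_I^2=\sum_k\gamma_{I,k}^2$ are $\gamma^2$-Carleson. Then $G_k=\sum_I\psi_{I,k}$ satisfy
$$\Big\|\Big(\sum_k|G_k|^2\Big)^{1/2}\Big\|_q^q+\Big\|\sup_l\Big|\sum_{k<l}G_k\Big|\Big\|_q^q\lesssim\gamma^{q-2}\sum_I\gamma_I^2|I|.$$
\end{lemma}

\begin{proof}
We may take $\theta=0$. By \eqref{partial} and Littlewood--Paley theory, the first term controls the second. Apply the $\ell^2$-valued Littlewood--Paley inequality to $(\bar z_kG_k)_k$, and then Cauchy--Schwarz at each scale. This bounds the first term by a multiple of
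$$\Big\|\sum_{j,k}\Big|\sum_{j(I)=j}\psi_{I,k}\Big|^2\Big\|_{q/2}^{q/2}\lesssim\Big\|\sum_I\gamma_I^2w_I^2\Big\|_{q/2}^{q/2},$$
and Lemma \ref{embed} applies.
\end{proof}

For a vector $v=(v_k)$ of $C^1$ functions on $I$, put
$$Z_I(v)=1_I\sup_l\Big|\sum_{k\succ I,\ k\ge l}z_kv_k\Big|.$$
We use Zygmund's inequality in the form
\begin{equation}\label{zygmund}
\|Z_I(v)\|_q\lesssim\|v\|_I|I|^{1/q}.
\end{equation}
For constant $v_k$ this is Lemma \ref{treesum} with one interval and $\psi_{I,k}=v_kz_ke(2\cdot/|I|)\chi_I$. In general, write $v_k(x)=v_k(\inf I)+\int_I1_{y<x}v_k'(y)\,dy$ and use Minkowski's inequality.

We also need a version of \eqref{zygmund} with a supremum over $I$. Let $u$ be a smooth symbol supported in $[-20,20]$ with $\|u\|_{C^{20}}\lesssim1$, and let $u_I$ denote the multiplier with symbol $u(|I|\,\cdot)$.

\begin{proposition}\label{maximal}
Let $0<\lambda\lesssim1$, and let $F=(F_k)$ satisfy
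\begin{equation}\label{normal}
\int\sum_k|F_k|^2w_J^2\lesssim|J|.
\end{equation}
\begin{itemize}
\item[(i)] Let $Y(x)$ be the supremum of $|\sum_{k\succ I,\,k\ne k^*}z_k(x)u_IF_k(x)|$ over all $I$ with $x\in I\subset J$ and all integers $k^*$ such that
\begin{equation}\label{small}
\sum_{k\succ I,\ k\ne k^*}\|u_IF_k\|_I^2\le\lambda^2,
\end{equation}
an empty supremum being $0$. Then $\int_JY^q\lesssim\lambda^{q-2}|J|$.
\item[(ii)] There is a family $\Sc\ni J$ of subintervals of $J$ with $\sum_{S\in\Sc}|S|\lesssim\lambda^{-2}|J|$ and the following property. Let $Y(x)$ be the supremum of
$$\Big|\sum_{k\succ I}z_k(x)\big(u_IF_k(x)-u_{I'}F_k(x)\big)\Big|$$
over all $x\in I\subset I'\subset J$ for which no $S\in\Sc$ satisfies $I\subset S\subsetneq I'$. Then $\int_JY^q\lesssim\lambda^{q-2}|J|$.
\end{itemize}
\end{proposition}

The proof is independent of the rest of the argument and is given in the Appendix. We shall check \eqref{normal} by the following observation. If $g=(g_k)$ is an $\ell^2$-valued symbol with $|g|\lesssim1$ and $|g'|\lesssim|J|$, and if $f\in L^2$ with $|f|\le1$, then
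\begin{equation}\label{local}
\int\sum_k|T_{g_k}f|^2w_J^2\lesssim\int|f|^2w_J^2\lesssim|J|.
\end{equation}
Indeed, the adjoint operator is bounded for the weight $w_J^{-2}$ by Plancherel's theorem and the product rule.

\section{Positive results: the main estimate}\label{positive}

\begin{definition}
A \emph{tile} is a pair $(I,\theta)$ with $\theta\in\R$. A \emph{forest} $\F$ is a finite set of tiles, and $\|\F\|=\sum_{(J,\theta)\in\F}|J|$. For $A>0$, $\F[A]$ is the set of tiles $(I,N)$ such that $I\subset J$ and $|N-\theta|\le A/|I|$ for some $(J,\theta)\in\F$. The \emph{entrance time} $t_\F(x,N)$ is the least $j$ with $(I_j(x),N)\in\F[11]$, or $j_1+1$ if there is none.
\end{definition}

Membership of $(I,N)$ in $\F[A]$ is preserved when $I$ is replaced by a subinterval. Given $f$ and a comb, put
$$d_{j,k}(x,N)=c_kD_j^{N+\xi_k}f(x)$$
if $k\in K$ and $k\succ j$, and $d_{j,k}=0$ otherwise. The main estimate says that, before the entrance time into a suitable forest, only one tooth matters.

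\begin{proposition}\label{main}
Let $f\in L^2$ with $|f|\le1$, let $0<\eta\le1/2$, and let at most $1/\eta$ combs be given. There are a forest $\F$ and a set $\Omega$ with
$$\|\F\|\lesssim\eta^{-400}\|f\|_2^2,\qquad|\Omega|\lesssim\eta\|f\|_2^2,$$
and the following property. For each $x\notin\Omega$ and $N\in\R$ there is an integer $k^*$ such that all the combs satisfy
$$\Big|\sum_{k\ne k^*}\ \sum_{j<t_\F(x,N)}d_{j,k}(x,N)\Big|\lesssim\eta.$$
\end{proposition}

We now deduce the positive part of Theorem \ref{vs}, of which Theorem \ref{marc} is the case $s=1$.

Call $m=\sum_{k\in K}m_k$ an \emph{$n$-step symbol} if each $m_k$ is a linear combination of the indicators of at most $n$ disjoint subintervals of $[2^k,2^{k+1}]$, with $|m_k|\le1$. It suffices to show that such symbols satisfy
\begin{equation}\label{step}
\|\CC_mf\|_p\lesssim n^{\max(1/p,1/2)+\eps}\|f\|_p\qquad(1<p<\infty,\ \eps>0).
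\end{equation}
To see this, let $\|m\|_{V_s}\le1$. By reflection, dilation and Fatou's lemma, we may suppose that $m$ is supported in the blocks $[2^k,2^{k+1}]$, $k\in K$. We then use the decomposition of \cite{crs}. On each block let $v(\xi)$ be the $s$th power of the $s$-variation of $m$ on $[2^k,\xi]$. The sets $\{i2^{-l}\le v<(i+1)2^{-l}\}$ are at most $2^l+1$ intervals, and $m$ oscillates by at most $2^{-l/s}$ on each. Approximate $m$ by a constant on each interval and take differences in $l$. This expresses $m$, almost everywhere, as $\sum_{l\ge0}O(2^{-l/s})m^{(l)}$ with $(2^l+1)$-step symbols $m^{(l)}$. The bounds \eqref{step} are summable when $\max(1/p,1/2)<1/s$.

By real interpolation, \eqref{step} follows if we prove, for $\sigma\in\{1,2\}$, $\sigma<p<\infty$, $|f|\le1_E$ with $0<|E|<\infty$, and $\alpha>0$, that
\begin{equation}\label{weak}
|\{\CC_mf>Cn^{1/\sigma+\eps}\alpha\}|\lesssim\alpha^{-p}|E|.
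\end{equation}
Take $j_1=\max K-20$ and $j_0\le\min K-20$. Since $m*\rho_{j_0}\to m$ in $L^1$ as $j_0\to-\infty$, it suffices to prove \eqref{weak} for $m*\rho_{j_0}$. There are $2n$ combs such that each $m_k$ is almost everywhere the sum of their $k$th teeth. Apply Proposition \ref{main} to these combs with
$$\kappa=\min(\alpha,\alpha^{-1}),\qquad\eta=(\kappa/2n)^{p+4}.$$
Then $|\Omega|\lesssim\alpha^{-p}|E|$. Fix $x\notin\Omega$ and $N$, and put $t=t_\F(x,N)$ and $t_k=\min(t,k-19)$. With $m_{k^*}=0$ if $k^*\notin K$, we have
\begin{equation}\label{split}
\begin{split}
m*\rho_{j_0}={}&\sum_{k\ne k^*}m_k*(\rho_{j_0}-\rho_{t_k})+m_{k^*}*(\rho_{j_0}-\rho_{t_{k^*}})\\
&+\sum_{k<t+20}m_k*\rho_{k-19}+\sum_{k\succ t}m_k*\rho_t.
\end{split}
\end{equation}
We translate each of the four terms by $N$, apply it to $f$, and evaluate at $x$.

By \eqref{telescope} and Proposition \ref{main}, the first term contributes $O(n\eta)=O(\alpha)$.

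The second term is a difference of two averages of translates of $m_{k^*}$. By H\"older's inequality it contributes at most $2n^{1/r'}\mathcal V^rf(x)$. Choose $r>2$ with $r'<p$ and $1/r'\le1/\sigma+\eps$. Then \eqref{var} shows that this contribution is consistent with \eqref{weak}.

For the third term put $m^\flat=\sum_km_k*\rho_{k-19}$. This symbol satisfies the hypothesis of \eqref{mikhlin} uniformly in $n$. By \eqref{partial} the third term contributes $O(M\CC_{m^\flat}f(x))$, which is again acceptable.

The fourth term vanishes if $t=j_1+1$. Otherwise there is a $(J,\theta)\in\F$ with $x\in J$ for which it contributes at most
$$\Phi_{J,\theta}(x)=\sup_{j(J)\le t\le j_1}\ \sup_{|N-\theta|\le11\cdot2^t}\Big|\sum_{k\succ t}T_{(m_k*\rho_t)(\cdot-N)}f(x)\Big|.$$
Fix $\sigma<p_1<p$. We show in the next section that, for all sufficiently large $q$ and all $0<\beta\le1$,
\begin{equation}\label{fine}
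\|\Phi_{J,\theta}\|_{L^q(J\cap\{M1_E\le\beta\})}\lesssim\big(\eta^{-3/q}n^{1/\sigma}\beta^{1/p_1}+n\eta^{1/2}\big)|J|^{1/q}.
\end{equation}
Take $\beta=\min(1,\alpha^p)$, so that $|\{M1_E>\beta\}|\lesssim\alpha^{-p}|E|$. With $\delta=\min(1,p/p_1-1)$ we have $\beta^{1/p_1}\le\alpha\kappa^\delta$ and $n\eta^{1/2}\le\alpha\kappa^\delta$. Chebyshev's inequality gives
$$\sum_{(J,\theta)\in\F}|\{x\in J:M1_E\le\beta,\ \Phi_{J,\theta}>n^{1/\sigma+\eps}\alpha\}|\lesssim\eta^{-403}(\kappa^\delta n^{-\eps})^q|E|.$$
If $q\min(\delta,\eps)\ge404(p+4)$, this is $O(\kappa^p|E|)$, and $\kappa^p\le\alpha^{-p}$. This proves \eqref{weak}, subject to \eqref{fine} and Proposition \ref{main}.

\section{Proof of \eqref{fine}}\label{fine-sec}

Let $q\ge4$ satisfy $q/p_1<q/\sigma-1$, and put $W=(M1_E)^{-q/p_1}$. Powers of $M1_E$ with exponent in $(0,1)$ are $A_1$ weights, uniformly in $E$ \cite{cr}. Hence $W\in A_{q/\sigma}$ uniformly in $E$. Every $n$-step symbol satisfies
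\begin{equation}\label{weighted}
\|T_mh\|_{L^q(W)}\lesssim n^{1/\sigma}\|h\|_{L^q(W)}.
\end{equation}
For $\sigma=1$ this is Kurtz's theorem \cite{kurtz} that the Marcinkiewicz and Littlewood--Paley theorems hold on $L^q(W)$ for $W\in A_q$. For $\sigma=2$, that Littlewood--Paley inequality and Cauchy--Schwarz bound the left side by a multiple of $n^{1/2}\|(\sum_\omega|S_\omega h|^2)^{1/2}\|_{L^q(W)}$, where $\omega$ runs over the disjoint intervals of $m$. Such square functions are bounded on $L^q(W)$ for $q>2$ and $W\in A_{q/2}$, by Rubio de Francia \cite[Theorem 6.1]{rdf}.

Modulating $f$, we may take $\theta=0$. Write $N=2^t\nu$ and use $\sup|g|\lesssim\int(|g|+|g'|)$ on $|\nu|\le11$. By Minkowski's inequality it suffices to prove \eqref{fine} with $\sup_t|A_{t,t}|$ in place of $\Phi_{J,0}$, where
$$A_{t,t'}=\sum_{k\succ t}T_{m_k*\varrho_{t'}}f,\qquad\varrho_t=2^{-t}\varrho(2^{-t}\cdot),$$
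and $\varrho$ is one fixed function $\rho(\cdot-\nu)$ or $\rho'(\cdot-\nu)$.

We first reduce the supremum to a controlled family of intervals. Put $h=H*\rho_{j(J)}$ and $c=\int\varrho$. Choose smooth $u^\pm$ supported in $[-20,20]$, with $u^+=H*\varrho-c$ on $[0,\infty)$ and $u^-=H*\varrho$ on $(-\infty,2]$. For $t\ge j(J)$,
$$H*\varrho_t=ch+u^+(2^{-t}\cdot)h+u^-(2^{-t}\cdot)(1-h).$$
For each comb put $F_k^+=T_h(c_k\bar z_kP_kf)$ and $F_k^-=T_{1-h}(c_k\bar z_kP_kf)$ if $k\succ J$, and $F_k^\pm=0$ otherwise. These satisfy \eqref{normal} by \eqref{local}. If $I\subset I'\subset J$, $t=j(I)$ and $t'=j(I')$, then
$$A_{t,t}-A_{t,t'}=\sum_{\text{combs}}\sum_\pm\sum_{k\succ I}z_k(u_I^\pm F_k^\pm-u_{I'}^\pm F_k^\pm).$$
Apply Proposition \ref{maximal}(ii) with $\lambda=\eta$ to each of these $4n$ sums. Let $\Sc$ be the union of the resulting families and $Y$ the sum of the resulting functions. Then
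$$\sum_{S\in\Sc}|S|\lesssim\eta^{-3}|J|,\qquad\|Y\|_{L^q(J)}\lesssim n\eta^{1/2}|J|^{1/q}.$$
Given $x\in J$ and $t$, take for $I'$ the smallest $S\in\Sc$ containing $I_t(x)$. By \eqref{partial}, $|\chi_SA_{t,j(S)}|\lesssim M(\chi_SA_{j(S),j(S)})$. Thus on $J$
\begin{equation}\label{approx}
\sup_t|A_{t,t}|\lesssim Y+\Big(\sum_{S\in\Sc}M(\chi_SA_{j(S),j(S)})^q\Big)^{1/q}.
\end{equation}

Now fix $S$ and write $A_{j(S),j(S)}=T_gf$, where $g=\sum_{k\succ S}m_k*\varrho_{j(S)}$. Both $g$ and $g'/|S|$ are integrals of translates of an $n$-step symbol against measures of bounded mass. So both obey \eqref{weighted}. Write $f=\ell f_S$ with $\ell(x)=1+i(x-x_S)/|S|$. The commutator of $T_g$ with $\ell$ is a constant multiple of $T_{g'/|S|}$, so
$$|\chi_ST_gf|\lesssim|T_gf_S|+|T_{g'/|S|}f_S|.$$
Since $W=1$ almost everywhere on $E$, we have $\|f_S\|_{L^q(W)}^q\lesssim|S|$. As $M$ is bounded on $L^q(W)$,
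$$\int_{M1_E\le\beta}M(\chi_ST_gf)^q\le\beta^{q/p_1}\int M(\chi_ST_gf)^qW\lesssim\beta^{q/p_1}n^{q/\sigma}|S|.$$
Summing over $S$ in \eqref{approx} gives \eqref{fine}.\qed

\section{Proof of Proposition \ref{main}: selection of forests}\label{select-sec}

Fix $f\in L^2$ with $|f|\le1$. Let $\Psi(I,\theta)$ be the set of functions $\psi$ with $|\psi|\le w_I^{10}$ and spectrum in $\theta+|I|^{-1}[\frac12,5]$, and put
$$a(I,\theta)=|I|^{-1}\sup_{\psi\in\Psi(I,\theta)}|\langle f,\psi\rangle|.$$
Given a comb and a forest $\G$, possibly empty, put
$$a_k(I,\theta)=\begin{cases}a(I,\theta+\xi_k)&\text{if }k\succ I\text{ and }(I,\theta+\xi_k)\notin\G[10],\\0&\text{otherwise,}\end{cases}$$
and $\mathbf a=(\sum_ka_k^2)^{1/2}$. The forest $\G$ will record the places where a single tooth is large. For each $I,\theta,k$ choose $\psi_{I,\theta,k}\in\Psi(I,\theta+\xi_k)$ with
$$\langle f,\psi_{I,\theta,k}\rangle\ge\tfrac12|I|a_k(I,\theta).$$

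We always have
\begin{equation}\label{apriori}
\sum_{I\subset J}\mathbf a(I,\theta)^2|I|\lesssim|J|,
\end{equation}
and in particular $\mathbf a\lesssim1$. Indeed, let $\Sigma$ be the left side and let $G=\sum_{I\subset J}\sum_ka_k(I,\theta)\psi_{I,\theta,k}$. The spectra belonging to different pairs $(j(I),k)$ have bounded overlap. Hence both $G$ and $(x-x_J)G/|J|$ have $L^2$ norm $O(\Sigma^{1/2})$, and $\Sigma\le2\|G\|_1\lesssim|J|^{1/2}\Sigma^{1/2}$.

Given also a forest $\F$ and a set $\Omega$, call a tile $(I,\theta)$ \emph{free} if $(I,\theta)\notin\F[10]$ and $I\not\subset\Omega$. We wish to arrange that
\begin{equation}\label{size}
\sum_{I\subset J:\ (I,\theta)\text{ free}}\mathbf a(I,\theta)^2|I|\le\lambda^2|J|\qquad\text{for all tiles }(J,\theta).
\end{equation}
This property persists when $\F$ or $\Omega$ is enlarged.

\begin{lemma}\label{select}
Let $0<\lambda<1$, and suppose that
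\begin{equation}\label{teeth}
\sum_{I\subset J}a_k(I,\theta)^2|I|\le\lambda^{24}|J|\qquad\text{for all }k,J,\theta.
\end{equation}
Then \eqref{size} holds for some $\F,\Omega$ with $\|\F\|\lesssim\lambda^{-4}\|f\|_2^2$ and $|\Omega|\lesssim\lambda^2\|f\|_2^2$. If the comb has only one tooth, then \eqref{teeth} is not needed and one may take $\Omega=\emptyset$.
\end{lemma}

\begin{proof}
We use the selection procedure of Lacey and Thiele \cite{lt}. The new issue is the interaction between different teeth.

Start with $\F=\emptyset$. At each stage let $\Omega$ be the union of all $J$ with
$$\sum_{(I,\theta)\in\F:\ I\subset J}|I|>\lambda^{-6}|J|,$$
so that $|\Omega|\le\lambda^6\|\F\|$. In the case of one tooth, keep $\Omega=\emptyset$ instead. By Plancherel's theorem, the frequencies of the tiles violating \eqref{size} form a bounded set. If there are such tiles, choose one, $T=(I_T,\theta_T)$, whose frequency is within $2^{j_0}/10$ of the supremum. Let $\mathcal I_T$ be the set of $I\subset I_T$ for which $(I,\theta_T)$ is currently free. Add $T$ to $\F$ and repeat.

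We shall show that $\|\F\|\lesssim\lambda^{-4}\|f\|_2^2$ at every stage. Since $|I_T|\ge2^{-j_1}$, the procedure then stops, and the lemma follows. The construction has three properties.
\begin{itemize}
\item[(a)] If $\theta_T-\theta_{T'}\ge2^{j_0}$, then $T$ was chosen before $T'$. This is because the set of violating tiles decreases.
\item[(b)] If $T$ was chosen before $T'$, $I'\in\mathcal I_{T'}$ and $|\theta_T-\theta_{T'}|\le10/|I'|$, then $I'\not\subset I_T$. In particular, for fixed $I$, the $\theta_T$ with $I\in\mathcal I_T$ are $10/|I|$-separated.
\item[(c)] If there is more than one tooth, then $\sum_{I_T\subset J}|I_T|\le2\lambda^{-6}|J|$ for all $J$. This is because $I_T\not\subset\Omega$ when $T$ is chosen.
\end{itemize}
Put
$$G_{T,k}=\sum_{I\in\mathcal I_T}a_k(I,\theta_T)\psi_{I,\theta_T,k},\qquad G=\sum_{T,k}G_{T,k}.$$
Then $\lambda^2\|\F\|\le2\|f\|_2\|G\|_2$, so it suffices to prove $\|G\|_2^2\lesssim\|\F\|$. We expand $\|G\|_2^2$ into the terms $\langle G_{T,k},G_{T',k'}\rangle$.

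\emph{Terms with $k=k'$.} By Cauchy--Schwarz in $k$, their total is at most twice the sum of
\begin{equation}\label{pair}
\mathbf a(I,\theta_T)\,\mathbf a(I',\theta_{T'})\int w_I^{10}w_{I'}^{10}
\end{equation}
over $I\in\mathcal I_T$ and $I'\in\mathcal I_{T'}$, of scales $j\le j'$, such that $\theta_T+2^j[\frac12,5]$ meets $\theta_{T'}+2^{j'}[\frac12,5]$. If $j'<j+5$, then by (b) the two intervals and either one of $T,T'$ determine the other up to $O(1)$ choices. Schur's test and \eqref{apriori} bound this part by $O(\|\F\|)$.

Next fix $(T,I)$ and consider its partners $(T',I')$ with $j'\ge j+5$. They satisfy
$$2^{j'-2}\le\theta_T-\theta_{T'}\le5\cdot2^{j'}.$$
By (a) and (b), $I'$ is disjoint from $I_T$, and $I'$ determines $T'$. If $(T'',I'')$ is another partner, of scale $j''\ge j'+5$, then $3\cdot2^{j'}\le\theta_{T'}-\theta_{T''}\le5\cdot2^{j''}$. So $I''$ is disjoint from $I_{T'}$, and hence from $I'$. The intervals $I'$ therefore overlap at most five times. The quantity \eqref{pair} is $O(\int_{I'}w_I^5)$, so this part is bounded by a multiple of
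$$\sum_T\sum_{I\subset I_T}\int_{\R\setminus I_T}w_I^5\lesssim\sum_T\sum_{j\ge j(I_T)}2^{-j}\lesssim\|\F\|.$$

\emph{Terms with $k\ne k'$.} By symmetry let $k>k'$. The spectrum of $G_{T,k}$ lies in $\theta_T+[2^k,3\cdot2^k]$. Hence $\langle G_{T,k},G_{T',k'}\rangle$ vanishes unless $\theta_{T'}-\theta_T\in[2^{k-1},3\cdot2^k]$, and this condition determines $k$ from $T$ and $T'$. The total of these terms is therefore at most
$$2\int\Big(\sum_TU_T\Big)\Big(\sum_TU_T'\Big),\qquad U_T=\sup_k|G_{T,k}|,\quad U_T'=\sup_l\Big|\sum_{k<l}G_{T,k}\Big|.$$
Apply Lemma \ref{treesum} with $q=4$ to $G_{T,k}$ and to $(x-x_{I_T})G_{T,k}/|I_T|$. Using all $k$ together and \eqref{apriori}, we get $\|U_T'/w_{I_T}\|_4^4\lesssim|I_T|$. Using one $k$ at a time and \eqref{teeth}, we get
$$\|U_T/w_{I_T}\|_4^4\le\sum_k\|G_{T,k}/w_{I_T}\|_4^4\lesssim\lambda^{24}\sum_k\sum_{I\subset I_T}a_k(I,\theta_T)^2|I|\lesssim\lambda^{24}|I_T|.$$
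By (c) and Lemma \ref{embed}, $\|\sum U_T'\|_2^2\lesssim\lambda^{-6}\|\F\|$ and $\|\sum U_T\|_2^2\lesssim\lambda^6\|\F\|$. Cauchy--Schwarz finishes the proof.
\end{proof}

We next show that two teeth can meet $\G$ only for few modulations. Let $A\in\{10,11\}$. Call $k$ an \emph{$A$-loud} index of the tile $(I,\theta)$ if there is an $I'\supset I$ with $k\succ I'$ and $(I',\theta+\xi_k)\in\G[A]$. Loudness is preserved when $I$ is replaced by a subinterval.

\begin{lemma}\label{resonance}
Let at most $n$ combs, a forest $\G$ and $L\ge1$ be given. There are a forest $\mathcal R$ and a set $\Omega'$ with $\|\mathcal R\|\le2nL\|\G\|$ and $|\Omega'|\le\|\G\|/L$ such that, for $A\in\{10,11\}$, every tile $(I,\theta)\notin\mathcal R[A]$ with $I\not\subset\Omega'$ has at most one $A$-loud index, all combs being counted together.
\end{lemma}

\begin{proof}
Let $\Omega'=\{\sum_{(J,\zeta)\in\G}1_J>L\}$. Let $\mathcal R$ consist of the tiles $(J_1\cap J_2,\zeta_1-\xi_k)$ for which $(J_1,\zeta_1),(J_2,\zeta_2)\in\G$, $J_1\cap J_2\not\subset\Omega'$, $\zeta_1-\zeta_2\in[2^{k-1},2^{k+2}]$, and $\xi_k$ belongs to one of the combs. The two tiles determine $k$. The smaller of $J_1,J_2$ is contained in the intervals of at most $L$ tiles of $\G$. This gives the bound on $\|\mathcal R\|$.

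Suppose that $k>k'$ are $A$-loud for $(I,\theta)$, with frequencies $\xi_k$ and $\xi'_{k'}$ from possibly different combs. Let $I^*\supset I$ be the smaller of the two intervals in the definition of loudness. Then $k\succ I^*$, and there are $(J_1,\zeta_1),(J_2,\zeta_2)\in\G$ with $I^*\subset J_1\cap J_2$ and
$$|\theta+\xi_k-\zeta_1|,\ |\theta+\xi'_{k'}-\zeta_2|\le A/|I^*|\le11\cdot2^{k-20}.$$
Hence $\zeta_1-\zeta_2\in[2^{k-1},2^{k+2}]$. It follows that $I\subset\Omega'$ or $(I,\theta)\in\mathcal R[A]$.
\end{proof}

\section{Proof of Proposition \ref{main}: conclusion}\label{chain-sec}

We now convert \eqref{size} into a pointwise bound outside a very small set, and then sum over levels. This way of organizing the argument goes back to Carleson \cite{carleson}; see also \cite{dltt,demeter}. The use of band-limited cutoffs on a tree, with a separate boundary term, is taken from \cite{mtt}.

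\begin{lemma}\label{tent}
Fix a comb, $\G,\F,\Omega$ and $0<\lambda<1$. Suppose that \eqref{size} holds and that each free tile has at most one $10$-loud index. Then for each tile $(J,\theta)$ there is a set $\Omega_{J,\theta}$ of measure $O(\lambda^{200}|J|)$ with the following property. Let
$$x\in J\setminus(\Omega\cup\Omega_{J,\theta}),\qquad j(J)\le b\le b'\le j_1,\qquad|N-\theta|\le11\cdot2^b.$$
If $(I_{b'}(x),N)$ is not in $\F[11]$ and has no $11$-loud index other than $k^*$, then
$$\Big|\sum_{k\ne k^*}\sum_{j=b}^{b'}d_{j,k}(x,N)\Big|\lesssim\lambda^{1/4}.$$
\end{lemma}

\begin{proof}
Modulating $f$ and translating the forests, we may take $\theta=0$. Let $q=1000$. Call a function $Y$ \emph{negligible} if it does not depend on $N,b,b',k^*$ and $\int_J|Y|^q\lesssim\lambda^{(q-2)/2}|J|$. Such a function exceeds $\lambda^{1/4}$ only on a set of measure $O(\lambda^{200}|J|)$, which we put into $\Omega_{J,0}$.

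\emph{Step 1: replacing $N$ by $0$.} Put $F_k=c_k\bar z_kP_kf$ for $k\succ J$ and $F_k=0$ otherwise. Then \eqref{normal} holds by \eqref{local}. For $b\le j\le b'$, $I=I_j(x)$ and $|\nu|\le12$, put $u^\nu=\phi(\cdot-\nu)$ and
$$X_j(\nu)=\sum_{k\ne k^*}d_{j,k}(x,2^j\nu)=\sum_{k\succ I,\ k\ne k^*}z_k(x)u_I^\nu F_k(x).$$
Let $|\nu-2^{-j}N|\le\frac12$, and let $u$ be $u^\nu$ or one of its first two derivatives in $\nu$. Then $u$ is supported in $2^{-j}N+[\frac12,5]$, so the definition of $a$ gives $\|u_IF_k\|_I\lesssim a(I,N+\xi_k)$. For $k\succ I$ and $k\ne k^*$ the right side equals $a_k(I,N)$, since $k$ is not loud. The tile $(I,N)$ is free, so \eqref{size} gives \eqref{small} with $C\lambda$ in place of $\lambda$.

Proposition \ref{maximal}(i) now gives $|X_j^{(i)}(\nu)|\le Y^{\nu,i}(x)$ for these $\nu$ and $i=0,1,2$, where the $Y^{\nu,i}$ are uniformly negligible. By Minkowski's inequality $Y=\sum_i\int_{-12}^{12}Y^{\nu,i}\,d\nu$ is negligible. By the fundamental theorem of calculus,
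$$|X_j(\nu)|+|X_j'(\nu)|\lesssim Y(x)\qquad\text{when }|\nu-2^{-j}N|\le\tfrac12.$$
Thus the scales $j<b+5$ contribute $O(Y(x))$. For $j\ge b+5$ we have $|2^{-j}N|\le\frac12$, and replacing $N$ by $0$ at all these scales costs $\sum_jO(2^{-j}|N|Y(x))=O(Y(x))$.

Write $d_{j,k}=d_{j,k}(\cdot,0)$. Call $(I,k)$ \emph{active} if $I\subset J$, $k\succ I$, $(I,0)$ is free and $(I,\xi_k)\notin\G[10]$. It remains to bound the sum of $d_{j,k}(x)$ over $b+5\le j\le b'$, $k\succ j$, $k\ne k^*$. For all these terms $(I_j(x),k)$ is active, because $|N|\le2^j$. We split
$$d_{j,k}=\sum_{\substack{j(I)=j\\(I,k)\text{ active}}}\chi_Id_{j,k}+\omega_{j,k}d_{j,k},\qquad\omega_{j,k}=\sum_{\substack{j(I')=j\\(I',k)\text{ not active}}}\chi_{I'}.$$

\emph{Step 2: the active part.} We treat each residue class of $j$ modulo $5$ separately. For active $(I,k)$ with $j(I)$ in the class, put $\psi_{I,k}=\chi_Id_{j(I),k}$, and let $G_k=\sum_I\psi_{I,k}$. The definition of $a$ gives $|d_{j(I),k}|\lesssim a(I,\xi_k)w_I^{-10}$, so $|\psi_{I,k}|\lesssim a_k(I,0)w_I^2$. By \eqref{size}, Lemma \ref{treesum} and the Fefferman--Stein inequality \cite{fs}, the function
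$$\Gamma=\sup_l\Big|\sum_{k<l}G_k\Big|+\Big(\sum_k(MG_k)^2\Big)^{1/2}$$
has $\|\Gamma\|_q\lesssim\lambda|J|^{1/q}$. We put $\{\Gamma>\lambda^{1/2}\}$ into $\Omega_{J,0}$.

The active part is a difference of two partial sums $\sum_{k\ne k^*}\sum_{j(I)\le t}\psi_{I,k}(x)$, each of which is empty or has $t\ge j(J)$ in the given class. For $k<t+20$ the inner sum is $G_k(x)$, and these $k$ contribute $O(\Gamma(x))$. For $k\succ t$ the inner sum is $z_ku_{I_t(x)}(\bar z_kG_k)$, evaluated at $x$, where $u$ is a fixed symbol equal to $1$ on $[-5,5]$ and supported in $[-10,10]$. The vector $(\bar z_kG_k)$ satisfies \eqref{normal} by H\"older's inequality. Also $\|u_{I_t(x)}(\bar z_kG_k)\|_{I_t(x)}\lesssim MG_k(x)$, so \eqref{small} holds with $C\lambda^{1/2}$ in place of $\lambda$. By Proposition \ref{maximal}(i), these $k$ contribute at most a negligible function.

\emph{Step 3: the boundary part.} Let $\Sc$ consist of $J$, the maximal $S\subset J$ for which $(S,0)$ is not free, and the maximal $S\subset J$ for which $(S,0)$ has a $10$-loud index. This is a union of three families of disjoint intervals.

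Suppose that $|I|=|I'|$, that $(I,k)$ is active and that $(I',k)$ is not. We claim that some $S\in\Sc$ contains exactly one of $I,I'$. This is clear if $I'\not\subset J$ or $(I',0)$ is not free. Otherwise $k$ is the unique $10$-loud index of $(I',0)$. Let $S\supset I'$ belong to the third family. Its loud index is also loud for $(I',0)$, so it is $k$. Since $(I,k)$ is active, $I\not\subset S$. This proves the claim.

Consequently, for active $(I,k)$,
$$\|\omega_{j(I),k}\|_I\lesssim\delta_I:=\max_{S\in\Sc,\ |S|\ge|I|}\Big(1+\frac{\dist(I,\partial S)}{|I|}\Big)^{-10}.$$
The numbers $\delta_I$, $I\subset J$, are $O(1)$-Carleson. Indeed, for $I\subset J'$, an endpoint of $S$ is either no closer to $I$ than $\partial J'$ is, or is interior to $J'$, in which case $S\subset J'$. Summing over scales gives
$$\sum_{I\subset J'}\delta_I|I|\lesssim|J'|+\sum_{S\in\Sc,\ S\subset J'}|S|\lesssim|J'|.$$
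For active $(I,k)$ and $j=j(I)$ we have $\|\bar z_k\omega_{j,k}d_{j,k}\|_I\lesssim\delta_Ia_k(I,0)$. The boundary part is thus at most
$$\sum_{I\subset J}1_I\Big(\Big|\sum_{k:\ (I,k)\text{ active}}\omega_{j(I),k}d_{j(I),k}\Big|+C\lambda\delta_I\Big),$$
where the last term allows for the omission of $k^*$. By \eqref{zygmund} and \eqref{size}, the term indexed by $I$ has $L^{2q}$ norm $O(\lambda\delta_I|I|^{1/2q})$. By Lemma \ref{embed} the sum has $L^q$ norm $O(\lambda|J|^{1/q})$, so it is negligible.
\end{proof}

We can now prove Proposition \ref{main}. Let $l_0$ be the least integer with $2^{-l_0}\le\eta^4$, and let $l\ge l_0$. For each $l$ we shall remove a set of measure $O(2^{-l}\|f\|_2^2)$. The set $\Omega$ of the proposition is the union of these sets.

\emph{One tooth.} Consider an auxiliary comb with a single tooth of index $k\succ j_1$ and coefficient $1$, and take $\G=\emptyset$. After all frequencies are translated by $\xi_k$, Lemmas \ref{select} and \ref{tent} for this comb become statements about $a(I,\theta)$ and $D_j^\theta f$. Apply Lemma \ref{select} with $\lambda=2^{-12l}$ and take unions. We obtain forests $\G_{l_0}\subset\G_{l_0+1}\subset\cdots$ with $\|\G_l\|\lesssim2^{48l}\|f\|_2^2$ and
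\begin{equation}\label{scalarsize}
\sum_{I\subset J:\ (I,\theta)\notin\G_l[10]}a(I,\theta)^2|I|\le2^{-24l}|J|\qquad\text{for all }J,\theta.
\end{equation}
Apply Lemma \ref{tent}, with $\G_l$ in the role of $\F$ and $\lambda=2^{-12l}$, to every tile of $\G_{l+1}$. Remove the resulting sets. We claim that, for $x\notin\Omega$,
\begin{equation}\label{scalar}
\Big|\sum_{j\le t}D_j^\theta f(x)\Big|\lesssim2^{-l}\qquad\text{whenever }(I_t(x),\theta)\notin\G_l[11].
\end{equation}
For each $l'\ge l$, the scales $j\le t$ with $(I_j(x),\theta)\in\G_{l'+1}[11]\setminus\G_{l'}[11]$ form an interval. By Lemma \ref{tent} they contribute $O(2^{-3l'})$. At any remaining scale $a(I_j(x),\theta)=0$ by \eqref{scalarsize}, and so $D_j^\theta f(x)=0$. This proves \eqref{scalar}.

\emph{The given combs.} At level $l$, define $a_k$ and loudness using $\G=\G_l$. By \eqref{scalarsize}, the hypothesis \eqref{teeth} holds with $\lambda=2^{-l}$. Apply Lemma \ref{select} to each comb, and apply Lemma \ref{resonance} with $L=2^{50l}$. Let $\Omega_l$ be the union of the sets obtained. Let $\F_l$ be the union of the forests obtained at the levels from $l_0$ to $l$. There are at most $2^l$ combs, so
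$$\|\F_l\|\lesssim2^{100l}\|f\|_2^2,\qquad|\Omega_l|\lesssim2^{-l}\|f\|_2^2.$$
For each comb, $\G_l,\F_l,\Omega_l$ and $\lambda=2^{-l}$ satisfy the hypotheses of Lemma \ref{tent}. Apply it to every tile of $\F_{l+1}$. Remove $\Omega_l$ and the resulting sets; the latter have total measure $O(2^l2^{-200l}2^{100l}\|f\|_2^2)$.

Fix $x\notin\Omega$ and $N$. The times $t_l=t_{\F_l}(x,N)$ are non-increasing in $l$. If $t_l>j_0$, then by Lemma \ref{resonance} the tile $(I_{t_l-1}(x),N)$ has at most one $11$-loud index at level $l$. Call it $k_l$. If there is none, or if $t_l=j_0$, let $k_l$ be an integer outside $K$. The choice of $k_l$ does not depend on the comb. By \eqref{scalar}, applied with $\theta=N+\xi_k$ up to the scale $\min(t-1,k-20)$,
\begin{equation}\label{quiet}
\Big|\sum_{j<t}d_{j,k}(x,N)\Big|\lesssim2^{-l}\qquad\text{if }k\ne k_l\text{ and }t\le t_l.
\end{equation}
For any one of the combs put $\Sigma_l=\sum_{k\ne k_l}\sum_{j<t_l}d_{j,k}(x,N)$. Then
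$$\Sigma_l-\Sigma_{l+1}=\sum_{k\ne k_l}\ \sum_{t_{l+1}\le j<t_l}d_{j,k}(x,N)+\sum_{j<t_{l+1}}\big(d_{j,k_{l+1}}(x,N)-d_{j,k_l}(x,N)\big).$$
If the first sum is not empty, then $(I_{t_{l+1}}(x),N)\in\F_{l+1}[11]$, and Lemma \ref{tent} bounds it by $O(2^{-l/4})$. The second sum vanishes if $k_l=k_{l+1}$. Otherwise it is $O(2^{-l})$, by \eqref{quiet} at level $l$ for $k_{l+1}$ and at level $l+1$ for $k_l$. Since $K$ is finite, \eqref{quiet} also shows that $\Sigma_l\to0$. Hence
$$|\Sigma_{l_0}|\lesssim2^{-l_0/4}\le\eta.$$
Proposition \ref{main} follows with $\F=\F_{l_0}$ and $k^*=k_{l_0}$.\qed

\section{Remarks on square functions and truncations}\label{remarks}

To prove Corollary \ref{lp}, let $m=\sum_\omega\pm1_\omega$ with independent random signs. By Khinchin's inequality, for all $x$ and $N$,
$$\Big(\sum_\omega|S_{N+\omega}f(x)|^2\Big)^{1/2}\lesssim\mathbb E|T_{m(\cdot-N)}f(x)|\le\mathbb E\,\CC_mf(x).$$
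Now apply Theorem \ref{marc}. Thus \eqref{var}, which is false for $r=2$, holds for $r=2$ and all $1<p<\infty$ when the partitions are translates of the dyadic one.

Theorem \ref{vs} also represents these multipliers pointwise as singular integrals. Let $\varphi$ be a Schwartz function with $\varphi(0)=1$, and let $T_m^R$ be the operator obtained by multiplying the kernel of $T_m$ by $\varphi(\cdot/R)$.

\begin{corollary}
Let $m$ be a $V_s$ multiplier, $1\le s<2$ and $s<p<\infty$. Then $\|\sup_{R>0}|T_m^Rf|\|_p\lesssim\|m\|_{V_s}\|f\|_p$. For $f\in L^p$ and any sequence $R_i\to\infty$, we have $T_m^{R_i}f\to T_mf$ almost everywhere.
\end{corollary}

\begin{proof}
The symbol of $T_m^R$ is $m*R\hat\varphi(R\,\cdot)$, so $|T_m^Rf|\le\|\hat\varphi\|_1\CC_mf$. Convergence holds everywhere for Schwartz $f$, and extends by density.
\end{proof}

The product form of the Marcinkiewicz theorem has no analogue of Theorem \ref{marc}, since $\CC_m$ is unbounded for the indicator of a quadrant in $\R^2$ \cite{feff}. In one dimension our argument leaves two endpoints open. One is the restricted weak type estimate at $p=s>1$, which is known for $\mathcal V^{s'}$ \cite{osttw}. The other is the sharp Orlicz estimate near $L^1$ for $s=1$, which would be the maximal counterpart of the theorem of Tao and Wright.

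\section{Appendix: proof of Proposition \ref{maximal}}

We compare $u_IF$ with a martingale, as in \cite{jsw}, and then use a chaining argument of the kind Bourgain used for maximal functions with several frequencies \cite{bourgain}.

Let $F_I\in\ell^2(K)$ be the average of $F$ over $I$, and put $\beta_I=\|u_IF-u(0)F_I\|_I$. We claim that
\begin{equation}\label{beta}
\sum_{I\subset J}\beta_I^2|I|\lesssim\int|F|^2w_J^2\lesssim|J|.
\end{equation}
It suffices to treat scalar $F$, and $\beta_I$ is a seminorm in $F$. If $F$ vanishes on $3J$, the decay of the kernel gives $\beta_I^2\lesssim|I||J|^{-2}\int|F|^2w_J^2$, which is enough. It remains to prove $\sum_I\beta_I^2|I|\lesssim\|F\|_2^2$. Expand $F=\sum_{i\in\Z}\Delta_iF$, where $\Delta_iF$ is the part of the Haar series with intervals of length $2^{-i}$. By Young's inequality it suffices to show that
\begin{equation}\label{haar}
\sum_{j(I)=j}\beta_I(\Delta_iF)^2|I|\lesssim2^{-|i-j|}\|\Delta_iF\|_2^2.
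\end{equation}
If $i\ge j$, the cancellation of the Haar functions gives $\beta_I(\Delta_iF)\lesssim2^{j-i}\inf_IM\Delta_iF$, and \eqref{haar} follows. If $i<j$, then $\Delta_iF$ is constant on dyadic intervals $Q$ of length $2^{-i-1}\ge|I|$, and $\beta_I(1_Q)\lesssim(1+\dist(I,\partial Q)/|I|)^{-2}$. Schur's test gives \eqref{haar} again. This proves \eqref{beta}.

Call $I\subset J$ \emph{bad} if $\beta_I>\lambda$, and \emph{good} otherwise. The bad intervals have total length $O(\lambda^{-2}|J|)$.

For $l\ge0$ define a family $\Sc_l$ from the top down. It contains $J$, and it contains $I\subsetneq J$ if $|F_I-F_S|>2^{-l}\lambda$, where $S$ is the smallest member of $\Sc_l$ strictly containing $I$. Let $\pi_lI$ be the smallest member of $\Sc_l$ containing $I$. By construction, and by the orthogonality of martingale differences between stopping times,
$$|F_I-F_{\pi_lI}|\le2^{-l}\lambda,\qquad\sum_{S\in\Sc_l}|S|\lesssim4^l\lambda^{-2}|J|.$$
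In particular
$$F_I-F_{\pi_0I}=\sum_{l\ge1}(F_{\pi_lI}-F_{\pi_{l-1}I}).$$
If $S$ is the smaller of $\pi_lI$ and $\pi_{l-1}I$, then $\pi_lS=\pi_lI$ and $\pi_{l-1}S=\pi_{l-1}I$. Moreover $Z_I(v)\le Z_S(v)$ for constant $v$. Hence, for every $I\subset J$,
$$Z_I(F_I-F_{\pi_0I})\le Y_1:=\sum_{l\ge1}\Big(\sum_{S\in\Sc_l\cup\Sc_{l-1}}Z_S(F_{\pi_lS}-F_{\pi_{l-1}S})^q\Big)^{1/q}.$$
By \eqref{zygmund},
$$\|Y_1\|_q\lesssim\sum_l2^{-l}\lambda(4^l\lambda^{-2}|J|)^{1/q}\lesssim\lambda^{1-2/q}|J|^{1/q}.$$
By \eqref{zygmund} and \eqref{beta}, the same bound holds for
$$Y_2=\Big(\sum_{I\text{ good}}Z_I(u_IF-u(0)F_I)^q\Big)^{1/q}.$$
For good $I$ we now have
\begin{equation}\label{good}
Z_I(u_IF-u(0)F_{\pi_0I})\lesssim Y_1+Y_2.
\end{equation}

To prove (ii), let $\Sc$ consist of $\Sc_0$, the bad intervals, and the children of bad intervals. If $I\ne I'$ are as in (ii), then both are good and $\pi_0I=\pi_0I'$. So (ii) follows by applying \eqref{good} to $I$ and to $I'$.

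To prove (i), call $(I,k^*)$ \emph{admissible} if \eqref{small} holds. Suppose first that $I$ is bad. Choose one admissible pair $(I,k_I)$, if there is any. Let $v^I$ be the vector $u_IF$ with the coordinates $k=k_I$ and $k<j(I)+20$ set to zero, so that $\|v^I\|_I\le\lambda$. If $(I,k^*)$ is admissible and $k^*\ne k_I$, then the sums omitting $k^*$ and $k_I$ differ by at most two terms, each at most $\lambda$. Thus the sum in (i) is at most $Z_I(v^I)+2\lambda$.

Suppose next that $I$ is good and $(I,k^*)$ is admissible. Put $S=\pi_0I$ and $v=u(0)F_S$. Then $\|u_IF-v\|_I\lesssim\lambda$, so
$$\sum_{k\succ I,\ k\ne k^*}|v_k|^2\lesssim\lambda^2.$$
By \eqref{good}, the sum in (i) differs from $\sum_{k\succ I,\,k\ne k^*}z_kv_k$ by $O(Y_1+Y_2+\lambda)$. Among all admissible pairs with a good interval that lead to this $S$, choose one, $(I_S,k_S)$, whose interval is longest. Let $\tilde v^S$ be $v$ with the coordinates $k=k_S$ and $k<j(I_S)+20$ set to zero, so that $|\tilde v^S|\lesssim\lambda$. For any of these pairs $(I,k^*)$, the sum $\sum_{k\succ I,\,k\ne k^*}z_kv_k$ differs from $\sum_{k\succ I}z_k\tilde v_k^S$ by at most two terms, each $O(\lambda)$. The latter sum is at most $Z_S(\tilde v^S)$ in modulus.

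Altogether,
$$Y\lesssim Y_1+Y_2+\lambda+\Big(\sum_{I\text{ bad}}Z_I(v^I)^q+\sum_{S\in\Sc_0}Z_S(\tilde v^S)^q\Big)^{1/q},$$
where undefined vectors are taken to be zero. The intervals in the last two sums have total length $O(\lambda^{-2}|J|)$, so (i) follows from \eqref{zygmund}.\qed

\end{document}
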